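\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Log-log blow-up solutions with a given radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study to what extent a solution of the mass-critical Schr\"odinger equation which blows up in the stable log-log regime is determined by its weak limit at the blow-up time. In dimensions one and two, and without symmetry, we prove that this limit, the energy and the momentum determine the solution, and that the energy can be prescribed arbitrarily. In particular, the radial log-log solutions with the same limit are parametrized by their energy.
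\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A singular solution of a critical dispersive equation typically splits into a concentrating bubble and a remainder, called the \emph{radiation}, which survives at the blow-up time. A basic model for this phenomenon is the mass-critical Schr\"odinger equation
\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{4/d}u,\qquad x\in\R^d,\quad d\in\{1,2\}.
\end{equation}
It is locally well-posed in $H^1$ (see \cite{C}) and preserves the mass, the energy and the momentum
\begin{equation*}
M(u)=\int|u|^2,\qquad E(u)=\int\frac{|\nabla u|^2}2-\frac{|u|^{2+4/d}}{2+4/d},\qquad P(u)=\operatorname{Im}\int\bar u\nabla u.
\end{equation*}
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+f(Q)=0$. Merle \cite{M2} classified the blow-up solutions with the minimal mass $M(Q)$, which have no radiation. Bourgain and Wang \cite{BW} then attached to them a smooth radiation, flat at the singular point. The stable blow-up mechanism is a different one. It was predicted in \cite{LPSS}, first constructed by Perelman \cite{P}, and described in the energy space by Merle and Rapha\"el. We recall their result, writing $\|\cdot\|_p$ for the norm of $L^p(\R^d)$.

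\begin{thm}[Merle--Rapha\"el \cite{MR1,MR2,MR3,MR4,MR5}, Rapha\"el \cite{R}]\label{thm:mr}
There exists $\alpha>0$ with the following property. Let $u$ be an $H^1$ solution of \eqref{eq:nls} with
\begin{equation}\label{eq:mass}
M(Q)<M(u)<M(Q)+\alpha,
\end{equation}
which blows up at a time $T<\infty$. Then there are $u^*\in L^2$ and parameters $\la(t)\to0$, $x(t)\to x_0$, $\gamma(t)\in\R$ such that
\begin{equation}\label{eq:radiation}
u(t)-\frac{e^{i\gamma(t)}}{\la(t)^{d/2}}Q\Big(\frac{\cdot-x(t)}{\la(t)}\Big)\to u^*\qquad\text{in }L^2,\text{ as }t\uparrow T.
\end{equation}
Moreover, either $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$ and $u^*\in H^1$, or
\begin{equation}\label{eq:loglog}
\|\nabla u(t)\|_2\approx\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{1/2}\qquad\text{and}\qquad u^*\notin H^1.
\end{equation}
Among the data satisfying \eqref{eq:mass}, those leading to \eqref{eq:loglog} form an open subset of $H^1$, which contains all those with negative energy.
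\end{thm}

We call $u$ a \emph{log-log solution} if \eqref{eq:mass} and \eqref{eq:loglog} hold. The radiation $u^*$ is the weak limit of $u(t)$, and it is natural to ask whether $u$ can be recovered from it. For equivariant wave maps, Jendrej, Lawrie and Rodriguez \cite{JLR} posed the problem of finding all the singular solutions with a given radiation. For a class of radiations they determined the blow-up rate, and conjectured that the solution is unique. Kim, Kwon and Oh \cite{KKO} point out that Bourgain--Wang solutions with the same radiation can concentrate at the scale $c(T-t)$ for any $c>0$, and ask to what extent the radiation determines the rate.

For \eqref{eq:nls}, a complete answer is known when $u^*=0$, by \cite{M2}; see also \cite{RS} for an inhomogeneous nonlinearity. The constructions with prescribed radiation in \cite{BW,MN} start from a regular $u^*$. In the log-log regime $u^*$ is rough (see \cite{MR5,KK}), since it is emitted by the bubble at all scales, and integration backward from the singularity does not apply directly, as observed in \cite{F}. To our knowledge, neither uniqueness nor non-uniqueness was known in this regime.

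The aim of this paper is to settle this point. Our main result is the following, where radial means even if $d=1$.

\begin{thm}\label{thm:main}
Let $u$ be a log-log solution with blow-up time $T$ and radiation $u^*$. Let $\cS$ be the set of the maximal $H^1$ solutions which satisfy \eqref{eq:mass}, blow up at time $T$ and have radiation $u^*$. Then:
\begin{itemize}
\item[(i)] every $\tilde u\in\cS$ satisfies $\|\tilde u(t)-u(t)\|_2\to0$, as $t\uparrow T$;
\item[(ii)] two elements of $\cS$ with the same energy and the same momentum coincide;
\item[(iii)] for every $e\in\R$ there is exactly one $u_e\in\cS$ with $E(u_e)=e$ and $P(u_e)=P(u)$. It is radial if $u$ is, and
\begin{equation*}
\|u_e(t)-u(t)\|_{H^1}\lesssim(T-t)^{1/4},\qquad\text{as }t\uparrow T.
\end{equation*}
\end{itemize}
\end{thm}

\begin{remark}
By (i) and \eqref{eq:radiation}, the radiation determines the asymptotic scale, position and phase of the bubble. This is in contrast with the case $u^*=0$, where scale and phase are free. By (iii), however, the radiation alone never determines a log-log solution. We do not know whether the momentum is constant on $\cS$ without symmetry; if it is, it can be dropped from (ii).
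\end{remark}

\begin{remark}
Like Theorem \ref{thm:mr}, our result relies on the spectral property recalled in Proposition \ref{prop:mr}(b). It is proved in \cite{MR1} for $d=1$, and with numerical assistance in \cite{FMR} for $d=2$.
\end{remark}

\begin{remark}
We estimate the difference of two solutions in both directions of time. A forward estimate, which gives little weight to low frequencies, shows that the bubbles converge to each other. A backward estimate, obtained by duality, shows that the difference is then controlled by $d+1$ scalar quantities, which are tied to the energy and the momentum. Several tools are borrowed. The algebra of the linearized operator goes back to Weinstein \cite{W}, and the virial form of the appendix to \cite{MR1}. Energy-virial estimates for a difference of blow-up solutions appear in \cite{RS}, the spaces $\dot H^\sigma\cap\dot H^1$ in \cite{MRS}, and the compactness scheme used for (iii) in \cite{M1}.
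\end{remark}

We give two consequences of the theorem.

\begin{example}[Radial solutions]
Radial functions have zero momentum. Hence, if $u$ is radial, the energy is a bijection from the set of the radial elements of $\cS$ onto $\R$.
\end{example}

\begin{example}[Solutions with positive energy]
Taking $e<0$ in (iii), we see that every log-log solution, whatever its energy, is asymptotic in $H^1$ to a solution with negative energy. Thus the solutions with negative energy already produce all the log-log radiations.
\end{example}

Theorem \ref{thm:main} is proved in the next section. An energy inequality, which is used twice, is postponed to the appendix.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We take $T=0$, and write $(g,h)=\operatorname{Re}\int g\bar h$, $\La=\frac d2+y\cdot\nabla$, and $\eta=\eta_1+i\eta_2$ with $\eta_1,\eta_2$ real. The real differential $f'(z)$ is a symmetric linear map of $\C=\R^2$, which depends polynomially on $z,\bar z$. We set
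\begin{equation*}
X=\dot H^{d/4}\cap\dot H^1,\qquad\cD(\eta)=\|\nabla\eta\|_2^2+\int e^{-|y|}|\eta|^2.
\end{equation*}
Then $H^1\subset X\subset\dot H^{1/2}\cap L^p$ for $4\leq p<\infty$. For each $c>0$ we have $\int e^{-c|y|}|\eta|^2\lesssim\cD(\eta)\lesssim\|\eta\|_X^2$, and
\begin{equation}\label{eq:ball}
\|\eta\|_{L^2(B)}\lesssim A^{d/4}\|\eta\|_X\qquad\text{for any ball $B$ of radius $A$.}
\end{equation}
The positive constants $c$ and $C$ may change from line to line.

The following proposition collects what we use from the log-log theory, besides Theorem \ref{thm:mr}. For (a) see \cite[Proposition 1]{MR4}, for (b) see \cite{MR1,FMR}, and for (c) see \cite{MR4,MR5,R}; see also \cite{PR} and the review in \cite{F}.

\begin{prop}[Merle--Rapha\"el]\label{prop:mr}
{\rm(a)} For small $b>0$ there are real radial functions $q_b$, of class $C^1$ in $b$, such that
\begin{gather*}
\|e^{c|y|}(q_b-Q)\|_{W^{1,\infty}}+\|e^{c|y|}\partial_bq_b\|_{W^{1,\infty}}\to0\qquad\text{as }b\to0,\\
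\big\|e^{c|y|}\big(\Delta q_b-q_b+\tfrac14b^2|y|^2q_b+f(q_b)\big)\big\|_{W^{1,\infty}}\lesssim e^{-c/b}.
\end{gather*}
We put $Q_b=e^{-ib|y|^2/4}q_b$ and $Q_0=q_0=Q$.

{\rm(b)} The quadratic form $H(\eta)=\|\nabla\eta\|_2^2+\frac12\big((y\cdot\nabla f'(Q))\eta,\eta\big)$ satisfies $H(\eta)\geq c\cD(\eta)$ whenever $\eta_1\perp Q,\La Q,y_jQ$ and $\eta_2\perp\La Q,\La^2Q,\partial_jQ$, for $1\leq j\leq d$.

{\rm(c)} Near its blow-up time, a log-log solution can be written as
\begin{equation*}
u(t,x)=\la^{-d/2}e^{i\gamma}(Q_b+\ep)\Big(t,\frac{x-x(t)}{\la}\Big),
\end{equation*}
with $C^1$ parameters $\la(t),b(t),\gamma(t),x(t)$. The time $s$ defined by $ds=\la^{-2}dt$ tends to infinity, $b\approx1/\log s$, and
\begin{equation*}
\|\nabla\ep\|_2+\Big|\frac{\la_s}\la+b\Big|+|b_s|+\Big|\frac{x_s}\la\Big|+|\gamma_s-1|\lesssim e^{-c/b}.
\end{equation*}
\end{prop}

Part (c) is usually stated for zero momentum. A Galilean transformation only adds errors $O(\la)$ to the last estimate.

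Fix a log-log solution $u$. From now on $s$ is large, so that $e^{-c/b}$ is bounded by a negative power of $s$. By (c),
\begin{equation}\label{eq:times}
\int_s^\infty\la^\sigma\,ds'\lesssim\la(s)^\sigma\log s\quad(\sigma>0),\qquad|\log|t||\approx|\log\la|\approx\frac s{\log s}.
\end{equation}
Integrating from the blow-up time we find $|x(t)-x_0|\lesssim s^{-c}\la$ and $\la^2=(2+O(s^{-c}))\int_t^0b\,dt'$. We may therefore replace $x(t)$ by $x_0$ and $\la$ by $(2\int_t^0b\,dt')^{1/2}$, and redefine $s$ and $\ep$ accordingly. Since $\ep$ is bounded in $L^2$, by interpolation we then have
\begin{equation}\label{eq:frame}
\la_s=-b\la,\qquad b\approx\frac1{\log s},\qquad\|\ep\|_X+|b_s|+|\gamma_s-1|\lesssim s^{-c}.
\end{equation}
We translate $x_0$ to the origin.

\begin{definition}
The \emph{rescaling} of a function $w(t,x)$ is $e^{-i\gamma}\la^{d/2}w(t,\la y)$, regarded as a function of $(s,y)$. A function $\delta(s)\geq0$ is \emph{negligible} if $\int_s^{s+1}\delta^2\lesssim s^{-c}$, and the letter $\delta$ always denotes such a function. We write $A\lessapprox B$ if $A\leq C(\log s)^CB$. Finally,
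\begin{equation*}
\rho(s)=\exp\big(s/\log^8s\big).
\end{equation*}
\end{definition}

The weight $\rho$ grows faster than any power of $s$, and more slowly than any positive power of $1/\la$. The rescaling of $u$ is $v=Q_b+\ep$. Like that of any other solution, it satisfies
\begin{equation}\label{eq:v}
v_s=i\big(\Delta v-\gamma_sv+f(v)\big)-b\La v.
\end{equation}
The corresponding linearized operator is
\begin{equation*}
\cA=-i\cH-b\La,\qquad\cH=-\Delta+1-f'(Q_b).
\end{equation*}

Let us compute its discrete modes. Write $q=q_b$ and $\eta=e^{-ib|y|^2/4}(\xi_1+i\xi_2)$. Then $\cA\eta=e^{-ib|y|^2/4}(L_-\xi_2-iL_+\xi_1)$, where
\begin{equation*}
L_-=-\Delta+1-\tfrac14b^2|y|^2-|q|^{4/d},\qquad L_+=L_--\tfrac4d|q|^{4/d}.
\end{equation*}
Up to errors $O(e^{-c/b}e^{-c|y|})$, the equation of $q$ gives
\begin{equation}\label{eq:algebra}
\begin{gathered}
L_-q=0,\qquad L_-(y_jq)=-2\partial_jq,\qquad L_-(|y|^2q)=-4\La q,\\
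L_+\partial_jq=\tfrac12b^2y_jq,\qquad L_+\La q=b^2|y|^2q-2q.
\end{gathered}
\end{equation}
We introduce the linear forms
\begin{align*}
m(\eta)&=(\xi_1,q)=(\eta,Q_b),\\
a_0^\pm(\eta)&=(\xi_1,b^2|y|^2q-2q)\mp2b(\xi_2,\La q),\\
a_j^\pm(\eta)&=b(\xi_1,y_jq)\mp2(\xi_2,\partial_jq),\qquad1\leq j\leq d,
\end{align*}
and set $a^\pm=(a_0^\pm,\dots,a_d^\pm)$ and $Z=|m|+|a^+|+|a^-|$. Let $\nu_0=2$ and $\nu_j=1$ for $j\geq1$. By \eqref{eq:frame} and \eqref{eq:algebra}, any solution of $\eta_s=\cA\eta+g$ satisfies
\begin{equation}\label{eq:ode}
\Big|\frac d{ds}m(\eta)-m(g)\Big|+\Big|\frac d{ds}a_j^\pm(\eta)\mp\nu_jb\,a_j^\pm(\eta)-a_j^\pm(g)\Big|\lesssim s^{-c}\min(\|\eta\|_2,\|\eta\|_X).
\end{equation}
Put $e_0=\La Q_b$ and $e_j=\partial_jQ_b$. A direct computation shows that all these forms vanish on $iQ_b,e_0,\dots,e_d$, with the exception of
\begin{equation}\label{eq:dual}
a_0^+(e_0)=-2b^2\|yq\|_2^2,\qquad a_j^+(e_j)=-b\|q\|_2^2,
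\end{equation}
and that
\begin{equation}\label{eq:pairing}
2b(\eta,ie_0)=a_0^-(\eta)+2m(\eta),\qquad2(\eta,ie_j)=a_j^-(\eta).
\end{equation}

\begin{lem}\label{lem:difference}
Let $\tilde v$ be the rescaling of an $H^1$ solution $\tilde u$, let $\theta(s)$ be a real $C^1$ function, and let $\eta=e^{i\theta}\tilde v-v$. Assume that $\|\eta\|_2\lesssim1$ and $\|\eta\|_X\lesssim s^{-c}$ on some interval. Then, on that interval,
\begin{equation}\label{eq:eta}
\eta_s=\cA\eta+iW\eta+i\theta_s(v+\eta),
\end{equation}
where $W(s,y)$ is a symmetric linear map of $\R^2$ such that
\begin{equation}\label{eq:W}
\|W\|_\infty+\|\nabla W\|_4\leq\delta,\qquad\|W\eta\|_X\leq\delta\|\eta\|_X.
\end{equation}
Moreover, for $1\leq j\leq d$,
\begin{equation}\label{eq:cons}
\begin{aligned}
|a_0^-(\eta)|&\lesssim\la^2|E(\tilde u)-E(u)|+s^{-c}\|\eta\|_X,\\
|a_j^-(\eta)|&\lesssim\la|P(\tilde u)-P(u)|+s^{-c}\min(\|\eta\|_2,\|\eta\|_X).
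\end{aligned}
\end{equation}
All the constants depend only on $u$ and on the constants in the assumptions.
\end{lem}

\begin{proof}
By \eqref{eq:v}, equation \eqref{eq:eta} holds with
\begin{equation*}
W=1-\gamma_s+W_0,\qquad W_0=\int_0^1f'(v+\tau\eta)\,d\tau-f'(Q_b).
\end{equation*}
Since $v$ and $\tilde v$ are bounded in $H^1$, the local theory bounds their gradients in the Strichartz space $L_s^{6/d}L_y^6$ on intervals of length at most one. As $\|\nabla g\|_4\leq\|\nabla g\|_2^{1/4}\|\nabla g\|_6^{3/4}$, the functions $\|\ep\|_{W^{1,4}}^k$ and $\|\eta\|_{W^{1,4}}^k$ are negligible for $1\leq k\leq4/d$. Now $W^{1,4}\subset L^\infty$ is an algebra and $f'$ has degree $4/d$, so $\|W_0\|_{W^{1,4}}$ is negligible. Together with $\|W_0\eta\|_{H^1}\lesssim\|W_0\|_{W^{1,4}}\|\eta\|_X$, this proves \eqref{eq:W}.

The second differential of $E$ is bounded on bounded subsets of $X$, and $E'(Q_b)=-Q_b+ibe_0$ up to an error as in \eqref{eq:algebra}. By \eqref{eq:pairing},
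\begin{align*}
\la^2\big(E(\tilde u)-E(u)\big)&=E(v+\eta)-E(v)=\tfrac12a_0^-(\eta)+O(s^{-c}\|\eta\|_X),\\
\la\big(P_j(\tilde u)-P_j(u)\big)&=P_j(v+\eta)-P_j(v)=-a_j^-(\eta)-\big(i\partial_j(2\ep+\eta),\eta\big).
\end{align*}
We obtain \eqref{eq:cons} by estimating the last term either in $L^2\times L^2$ or in $\dot H^{-1/2}\times\dot H^{1/2}$.
\end{proof}

The next lemma shows that the radiation records the parameter $b$. Fix a smooth function $0\leq\chi\leq1$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$, and let $\chi_r=\chi(\cdot/r)$.

\begin{lem}\label{lem:mass}
For $0\leq b'\leq b$ and $b\to0$,
\begin{equation}\label{eq:Qbmass}
M(Q_b)-M(Q_{b'})=\big(\tfrac14\|yQ\|_2^2+o(1)\big)(b^2-b'^2)+O(e^{-c/b}).
\end{equation}
If $\beta>0$ is small and $r\approx s^\beta\la(s)$, then, for any fixed $x_1\neq0$,
\begin{equation}\label{eq:ustar}
\int\chi_r|u^*|^2=M(Q_{b(s)})-M(Q)+O(s^{-c}),\qquad\int\chi_r(\cdot-x_1)|u^*|^2=O(s^{-c}).
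\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{prop:mr}(a), the function $D=q_{b'}-q_b$ is $o(1)(b-b')e^{-c|y|}$, and
\begin{equation*}
L_+D=\tfrac14(b'^2-b^2)|y|^2q_{b'}+O(D^2)+O(e^{-c/b}).
\end{equation*}
Pairing with $\La q_b$, and using \eqref{eq:algebra} and $(|y|^2Q,\La Q)=-\|yQ\|_2^2$, we get \eqref{eq:Qbmass}.

For fixed $r$ we have
\begin{equation}\label{eq:flux}
\frac d{dt}\int\chi_r|u|^2=2\operatorname{Im}\int\bar u\,\nabla\chi_r\cdot\nabla u=O\Big(\frac1{r\la}\Big).
\end{equation}
By \eqref{eq:times}, the integral of the right-hand side between $t(s)$ and $0$ is $O(s^{-\beta}\log s)$. By \eqref{eq:radiation}, $\int\chi_r|u|^2$ tends to $M(Q)+\int\chi_r|u^*|^2$ as $t\uparrow0$. At time $t(s)$ it equals $M(Q_b)+O(s^{-c})$, by \eqref{eq:ball} and \eqref{eq:frame}, provided $\beta$ is small. This proves the first formula in \eqref{eq:ustar}. The second is proved in the same way, with no contribution from the bubble.
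\end{proof}

We can now prove the forward estimate, which contains part (i) of the theorem.

\begin{prop}\label{prop:forward}
If $\tilde u\in\cS$, then $\|\tilde u-u\|_2\lesssim\rho^{-3/2}$.
\end{prop}

\begin{proof}
Since $u^*\notin H^1$, $\tilde u$ is a log-log solution. By Lemma \ref{lem:mass} and \eqref{eq:times}, the blow-up point is the only point $x_1$ such that $\int\chi_r(\cdot-x_1)|u^*|^2\gtrsim(\log|\log r|)^{-2}$ as $r\to0$. Hence $\tilde u$ also blows up at the origin.

Let $\tilde\la,\tilde b,\tilde\gamma,\tilde s$ be its parameters, normalized as in \eqref{eq:frame} and evaluated at the same time $t$ as those of $u$. By \eqref{eq:times} we have $\tilde s\approx s$, hence $\tilde b\approx b$ and $\tilde\la\approx\la$. Lemma \ref{lem:mass} applies to both solutions with the same $r$, and gives $|\tilde b-b|\lesssim s^{-c}$. It follows that $|\tilde\la/\la-1|\lesssim s^{-c}$. Thus the rescaling $\tilde v$ of $\tilde u$, taken with the parameters of $u$, satisfies
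\begin{equation*}
\|e^{i(\gamma-\tilde\gamma)}\tilde v-v\|_X\lesssim s^{-c}.
\end{equation*}
Since $(Q,\La^2Q)=-\|\La Q\|_2^2\neq0$, the implicit function theorem provides a $C^1$ phase $\theta=\gamma-\tilde\gamma+O(s^{-c})$ such that
\begin{equation*}
\eta=e^{i\theta}\tilde v-v\qquad\text{satisfies}\qquad(\eta,i\La^2Q)=0,\quad\|\eta\|_X\lesssim s^{-c}.
\end{equation*}
By Lemma \ref{lem:difference}, $\eta_s=\cA\eta+\theta_s\,iQ_b+g$ with $g=iW\eta+i\theta_s(\ep+\eta)$. We are in the setting of Lemma \ref{lem:energy} of the appendix, and \eqref{eq:mu} yields
\begin{equation}\label{eq:theta}
|\theta_s|\lesssim(1+\delta)\|\eta\|_X,\qquad\|g\|_X\leq\delta\|\eta\|_X.
\end{equation}

Let $N(s)=\sup_{s'\geq s}\|\eta(s')\|_X$. We claim that
\begin{equation}\label{eq:Z}
Z(\eta)\lesssim s^{-c}N+\la.
\end{equation}
For $a^-$ this follows from \eqref{eq:cons}. For $a^+$, \eqref{eq:ode} gives $|(\la^{\nu_j}a_j^+)_s|\leq\la^{\nu_j}\delta N$. Since $a_j^+$ is bounded, it suffices to integrate from infinity and use \eqref{eq:times}.

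For $m$ we use the radiation again. Fix $s$, and let $A=s^\beta$ and $r=A\la(s)$. The quantity $I=\int\chi_r(|\tilde u|^2-|u|^2)$ tends to $0$ as $t\uparrow0$. At a time $s'\geq s$, put $A'=r/\la(s')\geq1$. The identity in \eqref{eq:flux} and \eqref{eq:ball} give
\begin{equation*}
\Big|\frac{dI}{ds'}\Big|\lesssim\frac1{A'}\int_{|y|\leq2A'}\big(|\eta||\nabla(v+\eta)|+|v||\nabla\eta|\big)\lesssim(A')^{-1/2}N(s).
\end{equation*}
Hence $|I(s)|\lesssim A^{-1/2}N(s)\log s$, by \eqref{eq:times}. On the other hand,
\begin{equation*}
I(s)=\big(\eta,\chi_A(2Q_b+2\ep+\eta)\big)=2m(\eta)+O\big(A^{d/2}s^{-c}\|\eta\|_X\big),
\end{equation*}
with $c$ independent of the present choice of $\beta$. Taking $\beta$ small, we obtain \eqref{eq:Z}.

We now apply Lemma \ref{lem:energy} with the weight \eqref{eq:omega}. The function
\begin{equation*}
Y(s)=\la(s)+\sup_{s'\geq s}\|\eta(s')\|_\omega^2
\end{equation*}
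is finite and nonincreasing. By \eqref{eq:theta} and \eqref{eq:Z},
\begin{equation*}
c\|\eta\|_\omega^2-Cs^{-c}Y\leq\cE_\omega\leq CY,\qquad\frac d{ds}\cE_\omega\leq-\frac c{\log^7s}\,\cE_\omega+\delta Y.
\end{equation*}
Integrating from $s$ to $s^+=s+\log^8s$, we get $\|\eta(s^+)\|_\omega^2\lesssim s^{-c}Y(s)$. The same bound holds for $\la(s^+)$, and so $Y(s^+)\lesssim s^{-c}Y(s)$. Since $\rho(s^+)\leq3\rho(s)$, iteration shows that $Y\lesssim\rho^{-K}$ for every $K$. In particular, by \eqref{eq:theta}, $\theta$ has a limit $\theta_\infty$, and the rescaling $\zeta$ of $w=e^{i\theta_\infty}\tilde u-u$ satisfies
\begin{equation*}
\|\zeta\|_X\lesssim\rho^{-4},\qquad\|\zeta\|_2\lesssim1.
\end{equation*}

It remains to identify $\theta_\infty$. Fix $s$ and let $r=s^\beta\la(s)$ again. At times $s'\geq s$, the equation of $w$ gives
\begin{equation}\label{eq:wmass}
\Big|\frac d{ds'}\int\chi_r|w|^2\Big|\lesssim\frac{\la(s')}r\|\zeta\|_2\|\nabla\zeta\|_2+\big\||v|^{4/d}+|\tilde v|^{4/d}\big\|_2\|\zeta\|_4^2\lesssim\rho(s')^{-4}.
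\end{equation}
Using \eqref{eq:ball} at time $s$, we deduce that $\int\chi_r|w|^2\lesssim\rho(s)^{-3}$ at all later times. Since $w\rightharpoonup(e^{i\theta_\infty}-1)u^*$, Lemma \ref{lem:mass} implies
\begin{equation*}
|e^{i\theta_\infty}-1|^2\,b(s)^2\lesssim\rho(s)^{-3}.
\end{equation*}
As $s$ is arbitrary, $e^{i\theta_\infty}=1$. Then $w\to0$ in $L^2(|x|\geq r)$ by \eqref{eq:radiation}, so that $\limsup_{t\uparrow0}\|w\|_2^2\lesssim\rho(s)^{-3}$. Finally, \eqref{eq:wmass} also holds with $1$ in place of $\chi_r$, and its integration over $[s,\infty)$ completes the proof.
\end{proof}

We turn to the backward estimate. Functions of $t$ are regarded as functions of $s$, and $D_hw=|h|^{-1}(w(\cdot+h)-w)$ for $h\in\R^d\setminus\{0\}$.

\begin{prop}\label{prop:backward}
Assume that the rescaling $\zeta\in C([s_0,s_1];H^1)$ of $w$ solves $\zeta_s=\cA\zeta+iW\zeta$, with $\|W\|_\infty+\|\nabla W\|_4\leq\delta$. If $s_0$ is large, then for $s\in[s_0,s_1]$
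\begin{align}
(\rho\|w\|_2)(s)&\lessapprox(\rho\|w\|_2)(s_1)+\sup_{[s,s_1]}\rho\,|a^-(\zeta)|,\label{eq:back0}\\
(\rho\|D_hw\|_2)(s)&\lessapprox(\rho\|D_hw\|_2)(s_1)+\sup_{[s,s_1]}\rho\,\la^{-1}\|w\|_2.\label{eq:back1}
\end{align}
The constants and the required size of $s_0$ depend only on $u$ and on the bound for $\delta$.
\end{prop}

\begin{proof}
We first work on $J=[s,s']$, where $s'=\min(s+\log^9s,s_1)$. We claim that any solution of $z_s=\cA z+iWz+F$ satisfies
\begin{equation}\label{eq:smoothing}
\sup_J\|z\|_2\lessapprox\|z(s')\|_2+\sup_J\|z\|_{H^{-1}}+\int_J\|F\|_2.
\end{equation}
Let $n=\sup_J\|z\|_2+\int_J\|F\|_2$. Then
\begin{equation}\label{eq:zmass}
\Big|\frac d{ds}\|z\|_2^2\Big|\lesssim\int e^{-c|y|}|z|^2+\delta n^2+n\|F\|_2.
\end{equation}
On a subinterval $J'$ of length at most one, $\la$ is comparable to a constant $\la_0$. In the variables $(t/\la_0^2,x/\la_0)$, the function $z$ corresponds to a solution of the free Schr\"odinger equation with a source of size $O(n)$ in $L^1L^2$. We split it at a frequency $K\geq1$, and apply to the high frequencies the local smoothing estimate, which gains half a derivative in $L^2_{\rm loc}$ (see \cite{CS}). This gives
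\begin{equation*}
\int_{J'}\int e^{-c|y|}|z|^2\lesssim K^{-1}n^2+K^2\sup_J\|z\|_{H^{-1}}^2.
\end{equation*}
Take $K=\log^{10}s$ and integrate \eqref{eq:zmass} backward from $s'$. The total coefficient of $n^2$ is $o(1)$, and \eqref{eq:smoothing} follows.

Next we prove by duality that
\begin{equation}\label{eq:duality}
\sup_J\|\zeta\|_{H^{-1}}\lessapprox\|\zeta(s')\|_2+\sup_J|a^-(\zeta)|+s^{-c}\sup_J\|\zeta\|_2.
\end{equation}
At each time, $H^1$ is the direct sum of
\begin{equation*}
\mathcal V=\operatorname{span}_\R\{iQ_b,e_0,\dots,e_d\}\qquad\text{and}\qquad\mathcal N=\{\phi:\ a^+(\phi)=0,\ (\phi,i\La^2Q)=0\}.
\end{equation*}
This follows from \eqref{eq:dual}, which also shows that the coefficients of the $\mathcal V$-component of a unit vector are $\lessapprox1$. Fix $\sigma\in J$ and $\phi_0$ with $\|\phi_0\|_{H^1}=1$. Let $\phi(\sigma)$ be the $\mathcal N$-component of $\phi_0$, and solve on $[\sigma,s']$
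\begin{equation*}
\phi_s=\cA\phi+\psi,\qquad\psi=\mu\,iQ_b+\sum_{j=0}^d\mu_je_j,\qquad\phi\in\mathcal N.
\end{equation*}
Differentiating the constraints determines $\mu$ and $\mu_j$ as linear forms of $\phi$, bounded on $L^2$. This linear problem is therefore well-posed in $H^1$. By \eqref{eq:ode}, \eqref{eq:dual} and \eqref{eq:mu},
\begin{equation*}
|\mu_j|\lesssim s^{-c}\|\phi\|_2,\qquad|\mu|\lesssim\|\phi\|_{H^1}.
\end{equation*}
Let $\Phi=\sup_{[\sigma,s']}\|\phi\|_{H^1}$. Integrating \eqref{eq:ode} forward for $m$ and $a^-$, we find $Z(\phi)\lessapprox1+s^{-c}\Phi$. Lemma \ref{lem:energy}, with $\omega\equiv1$, then gives $\Phi^2\lessapprox1+s^{-c}\Phi^2$, that is $\Phi\lessapprox1$.

Since $\cH$ is symmetric and $\La$ is antisymmetric,
\begin{equation*}
\frac d{ds}(\zeta,i\phi)=(W\zeta,\phi)+(\zeta,i\psi).
\end{equation*}
By \eqref{eq:pairing}, both $(\zeta,i\psi)$ and $(\zeta(\sigma),i\phi_0-i\phi(\sigma))$ are $\lessapprox\sup_J(|m(\zeta)|+|a^-(\zeta)|)$ in absolute value. Moreover, by \eqref{eq:ode},
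\begin{equation*}
\sup_J|m(\zeta)|\lesssim\|\zeta(s')\|_2+s^{-c}\sup_J\|\zeta\|_2.
\end{equation*}
Thus $|(\zeta(\sigma),i\phi_0)|$ is bounded as in \eqref{eq:duality}, which proves that estimate.

Combining \eqref{eq:smoothing} and \eqref{eq:duality}, we get
\begin{equation}\label{eq:window0}
\|w(s)\|_2\lessapprox\|w(s')\|_2+\sup_J|a^-(\zeta)|.
\end{equation}
Now let $z$ be the rescaling of $D_hw$. Translations in $x$ commute with the free equation, so $z_s=\cA z+iWz+F$, where $F$ contains the difference quotient of $f'(Q_b)+W$. We have
\begin{equation*}
\|F\|_2\lesssim\la^{-1}(1+\delta)\|\zeta\|_4,\qquad\|z\|_{H^{-1}}\leq\la^{-1}\|\zeta\|_2.
\end{equation*}
By the Strichartz estimates, $\|\zeta\|_{L^2(J';L^4)}\lesssim\sup_{J'}\|\zeta\|_2$ on each subinterval $J'$ as above. Hence \eqref{eq:smoothing} gives
\begin{equation}\label{eq:window1}
\|D_hw(s)\|_2\lessapprox\|D_hw(s')\|_2+\sup_J\la^{-1}\|w\|_2.
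\end{equation}

It remains to iterate. Let $C\log^ks$ be the constant in \eqref{eq:window0}, let $B$ be the right-hand side of \eqref{eq:back0}, and put
\begin{equation*}
\Theta=\sup_{\sigma\in[s,s_1]}(\rho\|w\|_2)(\sigma)\log^{-k}\sigma.
\end{equation*}
Apply \eqref{eq:window0} on the interval $[\sigma,\sigma']$ starting at $\sigma$. Either $\sigma'=s_1$, or $\rho(\sigma')\geq\sigma^{1/2}\rho(\sigma)$. In both cases $(\rho\|w\|_2)(\sigma)\log^{-k}\sigma\leq\frac12\Theta+CB$. Hence $\Theta\leq2CB$, which gives \eqref{eq:back0}. In the same way, \eqref{eq:window1} implies \eqref{eq:back1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(ii)}]
Every element of $\cS$ is a log-log solution, so we may assume that the two solutions are $u$ and $\tilde u$. Let $w=\tilde u-u$, with rescaling $\zeta$. The proof of Proposition \ref{prop:forward} shows that $\|\zeta\|_X\lesssim\rho^{-4}$. Hence Lemma \ref{lem:difference} applies with $\theta=0$, and so does Proposition \ref{prop:backward}.

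Since $\rho\|w\|_2\to0$ and $\|D_hw\|_2\leq2|h|^{-1}\|w\|_2$, we can let $s_1\to\infty$ and then $h\to0$. We obtain
\begin{equation}\label{eq:infty}
\rho\|\zeta\|_2\lessapprox\sup_{[s,\infty)}\rho\,|a^-(\zeta)|,\qquad\rho\la^{-1}\|\nabla\zeta\|_2\lessapprox\sup_{[s,\infty)}\rho\la^{-1}\|\zeta\|_2.
\end{equation}
Let $G(s)=\sup_{[s,\infty)}\rho|a_0^-(\zeta)|$ and $G_1(s)=\sup_{[s,\infty)}\rho\sum_{j\geq1}|a_j^-(\zeta)|$. Both are finite and nonincreasing. The momenta are equal, so \eqref{eq:cons} and \eqref{eq:infty} give $G_1\leq\frac12(G+G_1)$ for large $s$. Therefore
\begin{equation}\label{eq:G}
\rho\|\zeta\|_2\lessapprox G.
\end{equation}

To use the equality of the energies we need to control $\nabla\zeta$, and for this we first improve the decay of $G$. By \eqref{eq:ode} and \eqref{eq:G},
\begin{equation*}
\big|\big(\la^{-2}a_0^-(\zeta)\big)_s\big|\leq\la^{-2}\rho^{-1}\delta\,G.
\end{equation*}
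Define $s^\sharp$ by $\la(s^\sharp)=\la(s)/2$. Then $s^\sharp-s\lesssim\log s$ and $\rho(s^\sharp)/\rho(s)\to1$, so that
\begin{equation*}
\big(\rho|a_0^-(\zeta)|\big)(s^\sharp)\leq\big(\tfrac14+o(1)\big)G(s).
\end{equation*}
Thus $G(s^\sharp)\leq G(s)/3$ for large $s$. Since $2^{3/2}<3$,
\begin{equation*}
G(s')\lesssim\big(\la(s')/\la(s)\big)^{3/2}G(s),\qquad s'\geq s.
\end{equation*}
Inserting this and \eqref{eq:G} in the second inequality of \eqref{eq:infty}, we find $\rho\|\zeta\|_{H^1}\lessapprox G$. The energies are equal, so \eqref{eq:cons} now gives $G\leq G/2$ for large $s$. Hence $\tilde u=u$ near the blow-up time, by \eqref{eq:G}, and at all times by uniqueness for the Cauchy problem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(iii)}]
Uniqueness follows from (ii). For the existence, let $s_n\to\infty$, with corresponding times $t_n$. As $n\to\infty$ and $\tau\to0$, the derivative of $\tau\mapsto E((1+\tau)v(s_n))$ tends to $E'(Q)Q=-M(Q)$. Hence there is $\tau_n=O(\la(s_n)^2)$ such that the solution $u_n$ with
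\begin{equation*}
u_n(t_n)=(1+\tau_n)u(t_n)
\end{equation*}
has energy $e$. Its momentum is $P(u)+O(\la(s_n)^2)$. Let $w_n=u_n-u$, with rescaling $\zeta_n$, so that $\|\zeta_n(s_n)\|_{H^1}\lesssim\la(s_n)^2$. We claim that, for some $s_0$ independent of $n$,
\begin{equation}\label{eq:bootstrap}
\|\zeta_n\|_{H^1}\leq\la^{3/2}\qquad\text{on }[s_0,s_n].
\end{equation}

Assume that this bound holds on $[\sigma,s_n]$, with $\sigma\geq s_0$. On this interval, Lemma \ref{lem:difference} applies with $\theta=0$ and with constants independent of $n$ and $\sigma$. It gives $|a^-(\zeta_n)|\lesssim s^{-c}\la^{3/2}$. The function $\rho\la^{1/2}$ is decreasing for large $s$, so \eqref{eq:back0} and then \eqref{eq:back1} yield
\begin{equation*}
\|w_n\|_2\lesssim s^{-c}\la^{3/2},\qquad\|\nabla w_n\|_2\lesssim s^{-c}\la^{1/2}.
\end{equation*}
If $s_0$ is large, it follows that $\|\zeta_n\|_{H^1}\leq\frac12\la^{3/2}$ on $[\sigma,s_n]$. By continuity and the local theory, $u_n$ exists on $[s_0,s_n]$ and satisfies \eqref{eq:bootstrap}.

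On compact subintervals of $[t(s_0),0)$, the sequence $u_n$ is bounded in $H^1$ and $\partial_tu_n$ is bounded in $H^{-1}$. Along a subsequence, $u_n(t)$ converges for every $t$, weakly in $H^1$ and strongly in $L^p_{\rm loc}$ for $p<\infty$. The limit $u_e$ solves \eqref{eq:nls}, and it is an $H^1$ solution by uniqueness in $L^\infty_{\rm loc}H^1$ (see \cite{C}). It is radial if $u$ is.

The rescaling $\zeta$ of $u_e-u$ satisfies $\|\zeta\|_{H^1}\leq\la^{3/2}$. Consequently,
\begin{equation*}
\|u_e-u\|_{H^1}+|P(u_e)-P(u)|\lesssim\la^{1/2}\lesssim|t|^{1/4}.
\end{equation*}
Thus $u_e$ has the same mass, momentum, blow-up time and radiation as $u$.

The energy is not weakly continuous, so we compute it by linearization. At a fixed time $s$, \eqref{eq:bootstrap} gives
\begin{equation*}
\la^2\big(e-E(u)\big)=E'(v)\zeta_n+O(\la^3),\qquad\la^2\big(E(u_e)-E(u)\big)=E'(v)\zeta+O(\la^3).
\end{equation*}
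Since $E'(v)\zeta_n\to E'(v)\zeta$, we get $|E(u_e)-e|\lesssim\la(s)$. Letting $s\to\infty$, we conclude that $E(u_e)=e$.
\end{proof}

\appendix
\section{}\label{sec:appendix}

Here we prove the energy inequality used in Propositions \ref{prop:forward} and \ref{prop:backward}. We begin with two coercivity estimates, which come from \cite{W} and \cite{MR1}. Let $L=-\Delta+1-(1+\frac4d)Q^{4/d}$ and
\begin{equation*}
\widetilde H(\eta)=H(\eta)-\frac{(\eta_1,L\La^2Q)(\eta_1,\La Q)}{\|\La Q\|_2^2}.
\end{equation*}
Let $S(\eta)$ be the sum of the squares of the scalar products of $\eta_1$ with $Q,|y|^2Q,y_jQ$, and of $\eta_2$ with $\La Q,\La^2Q,\partial_jQ$.

\begin{prop}\label{prop:coercive}
For every $\eta\in H^1$,
\begin{equation*}
\|\eta\|_{H^1}^2-(f'(Q)\eta,\eta)\geq c\|\eta\|_{H^1}^2-CS(\eta),\qquad\widetilde H(\eta)\geq c\cD(\eta)-CS(\eta).
\end{equation*}
\end{prop}

\begin{proof}
In each inequality, all the forms are continuous for the norm on the right-hand side, so it suffices to treat the case $S(\eta)=0$.

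By \cite{W}, $L$ is coercive on the orthogonal complement of $Q,|y|^2Q,y_jQ$. The operator $-\Delta+1-Q^{4/d}$ vanishes on $Q$ and is coercive on $Q^\perp$. Since $(Q,\La^2Q)\neq0$, it is also coercive on $(\La^2Q)^\perp$. This proves the first inequality.

For a real Schwartz function $g$ we have $H(g)=(Lg,\La g)$. From $L\La Q=-2Q$ we get, for the associated bilinear form,
\begin{equation*}
H(\eta,\La Q)=\tfrac12(\eta_1,L\La^2Q)+(\eta_1,\La Q),\qquad(\La Q,L\La^2Q)=2\|\La Q\|_2^2.
\end{equation*}
Hence $\La Q$ lies in the kernel of $\widetilde H$. Write $\eta=\eta'+\tau\La Q$, with $\tau\in\R$ and $\eta'_1\perp\La Q$. By Proposition \ref{prop:mr}(b), $\widetilde H(\eta)=H(\eta')\geq c\cD(\eta')$. Finally, $(\eta_1,|y|^2Q)=0$ and $(\La Q,|y|^2Q)\neq0$, so that $\tau^2\lesssim\cD(\eta')$ and $\cD(\eta)\lesssim\cD(\eta')$.
\end{proof}

We use two weights in the frequency variable $k$: either $\omega\equiv1$, or
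\begin{equation}\label{eq:omega}
\omega(s,k)=\min\big(|Rk|^{d/2},1\big),\qquad R=\log^3s.
\end{equation}
With the unitary Fourier transform, we define
\begin{equation*}
\|\eta\|_\omega^2=\int(|k|^2+\omega)|\hat\eta|^2\,dk,\qquad\cE_\omega=\|\eta\|_\omega^2-(f'(Q_b)\eta,\eta).
\end{equation*}
In the first case $\|\eta\|_\omega=\|\eta\|_{H^1}$, and in the second $\|\eta\|_X\lesssim\|\eta\|_\omega\lessapprox\|\eta\|_X$.

\begin{lem}\label{lem:energy}
Let $\eta$ be continuous in $s$ with values in $H^1$, and assume that
\begin{equation*}
\eta_s=\cA\eta+\mu\,iQ_b+g,\qquad(\eta,i\La^2Q)=0,
\end{equation*}
with $\mu\in L^1_{\rm loc}$ real and $g\in L^1_{\rm loc}H^1$. Then, for large $s$,
\begin{gather}
|\mu|\lesssim\|\eta\|_X+\|g\|_X,\label{eq:mu}\\
c\|\eta\|_\omega^2-Cb^{-4}Z(\eta)^2\leq\cE_\omega\leq C\|\eta\|_\omega^2,\label{eq:coercive}\\
\frac d{ds}\cE_\omega\leq-\frac\kappa{\log^7s}\|\eta\|_\omega^2+Cb^{-4}Z(\eta)^2+C\|g\|_\omega\|\eta\|_\omega,\label{eq:energy}
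\end{gather}
where $\kappa=0$ for $\omega\equiv1$, and $\kappa>0$ for the weight \eqref{eq:omega}.
\end{lem}

\begin{proof}
Write $\cD=\cD(\eta)$. Differentiating the orthogonality condition and using $Q_b\to Q$, we obtain
\begin{equation}\label{eq:mu2}
\mu=-\frac{(\eta_1,L\La^2Q)}{\|\La Q\|_2^2}+o(1)\cD^{1/2}+O(\|g\|_X),
\end{equation}
which proves \eqref{eq:mu}. Each scalar product in the definition of $m$ and $a^\pm$ is $O(b^{-2}Z(\eta))$. Hence
\begin{equation}\label{eq:S}
S(\eta)\leq Cb^{-4}Z(\eta)^2+o(1)\cD.
\end{equation}

Assume first that $\omega\equiv1$, so that $\cE_1=(\cH\eta,\eta)$. Then \eqref{eq:coercive} follows from Proposition \ref{prop:coercive} and \eqref{eq:S}. For the derivative we have the following identity, justified by the usual regularization:
\begin{equation*}
\frac12\frac d{ds}\cE_1=-b(\cH\eta,\La\eta)+\mu\big(\eta,\cH(iQ_b)\big)+(\cH\eta,g)+O(|b_s|\cD).
\end{equation*}
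Here the first product is understood after integration by parts:
\begin{equation*}
(\cH\eta,\La\eta)=\|\nabla\eta\|_2^2+\tfrac12\big((y\cdot\nabla f'(Q_b))\eta,\eta\big)=H(\eta)+o(1)\cD.
\end{equation*}
The equation of $q_b$ gives $\cH(iQ_b)=-b\La Q_b+O(e^{-c/b}e^{-c|y|})$. By \eqref{eq:mu2}, we arrive at
\begin{equation}\label{eq:virial}
\frac12\frac d{ds}\cE_1=-b\widetilde H(\eta)+o(b)\cD+(\cH\eta,g)+O(\|g\|_X\|\eta\|_X).
\end{equation}
Proposition \ref{prop:coercive} and \eqref{eq:S} now give \eqref{eq:energy} with $\kappa=0$.

For the weight \eqref{eq:omega}, let $\cL=\int_{|k|<1/R}\omega|\hat\eta|^2\,dk$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:low}
\int_{|k|<1/R}|\hat\eta|\,dk\lesssim R^{-d/2}\cL^{1/2}=o(b)\cL^{1/2}.
\end{equation}
Removing the frequencies $|k|<1/R$ from $\eta$ therefore changes $(f'(Q_b)\eta,\eta)$ and $S(\eta)$ by $o(1)\|\eta\|_\omega^2$. On the remaining frequencies $\omega=1$. Applying Proposition \ref{prop:coercive} to that part of $\eta$, we get \eqref{eq:coercive}.

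Finally, $\cE_\omega=\cE_1-(\Pi\eta,\eta)$, where $\Pi$ is the Fourier multiplier with symbol $1-\omega$. Since $k\cdot\nabla_k\omega=\frac d2\omega$ for $|k|<1/R$, we have $(\Pi\eta,\La\eta)=-\frac d4\cL$. Hence
\begin{equation*}
\frac12\frac d{ds}(\Pi\eta,\eta)=\frac d4\Big(b-\frac{R_s}R\Big)\cL+\big(\Pi\eta,if'(Q_b)\eta+\mu\,iQ_b\big)+(\Pi\eta,g).
\end{equation*}
We have $R_s/R=o(b)$. By \eqref{eq:mu2} and \eqref{eq:low}, the middle term is $o(b)\cL^{1/2}(\cD^{1/2}+\|g\|_X)$. We subtract this identity from \eqref{eq:virial}, and use $|(\cH\eta-\Pi\eta,g)|\lesssim\|\eta\|_\omega\|g\|_\omega$. The result is
\begin{equation*}
\frac d{ds}\cE_\omega\leq-cb(\cD+\cL)+Cb^{-4}Z(\eta)^2+C\|g\|_\omega\|\eta\|_\omega.
\end{equation*}
Since $\|\eta\|_\omega^2\leq(1+R^2)\cD+\cL$ and $bR^{-2}\approx\log^{-7}s$, this proves \eqref{eq:energy}.
\end{proof}

\end{document}
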